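\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=(\alph*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ord}{\mathrm{ord}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\supp}{\mathrm{Supp}}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\renewcommand{\O}{\mathcal O}
\newcommand{\J}{\mathcal J}
\newcommand{\W}{\mathcal W}
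\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}

\title{On a Uniform Version of Fujita's Freeness Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n$. We show that outside one fixed subset of codimension at least two, $R^if_*\omega_Y\otimes L^{n+1}$ is globally generated for every morphism $f\colon Y\to X$ from a smooth projective variety. We also show that $h^0(K_X+mL)\ge (m-n)^nL^n/n!$ for $m\geq n$, and that $|K_X+mL|$ is an embedding outside codimension two for $m\geq 2n+1$.
\end{abstract}

\maketitle

\section{Introduction}

Varieties are irreducible and, unless stated otherwise, defined over $\mathbb C$. Let $X$ be a smooth projective variety of dimension $n\ge1$ with an ample line bundle $L$. Fujita \cite{Fuj87} conjectured that $|K_X+mL|$ has no base points for $m\ge n+1$. Dimensions two, three and four were settled in \cite{Rei88}, \cite{EL93} and \cite{Kaw97}. Ye and Zhu \cite{YZ20} settled dimension five in a numerical form: $|K_X+L|$ is free as soon as $L^d\cdot Z\ge 6^d$ for all $d$-dimensional subvarieties $Z$. After a series of general bounds, among them \cite{AS95}, \cite{Hel97}, \cite{GL24} and \cite{Han26}, the conjecture was proved in all dimensions in the recent preprint \cite{OAI26}.

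When $L$ is also globally generated, freeness is one instance of a much more uniform statement. By Koll\'ar's vanishing theorem \cite{Kol86} and Castelnuovo--Mumford regularity, the same twist $L^{n+1}$ generates all direct images of canonical bundles and all multiplier ideals in their adjoint twists, however singular they are. Popa and Schnell proposed the following extension of Fujita's conjecture.

\begin{conj}[{\cite{PS14}}]\label{conj:PS}
Let $f\colon Y\to X$ be a morphism of smooth projective varieties and let $L$ be ample on $X$. Then $f_*\omega_Y^{k}\otimes L^{l}$ is globally generated for all $k\ge1$ and $l\ge k(n+1)$.
\end{conj}

Kawamata \cite{Kaw02} studied $R^if_*\omega_Y$ when $f$ is smooth outside a normal crossing divisor. Generation on a dense open set was obtained in \cite{Dut20}, \cite{Den21}, \cite{Iwa20} and \cite{DM19}. In arbitrary dimension these results use twists that are quadratic in $n$.

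The difficulty lies at the points where $f$ degenerates. The usual proofs of freeness construct a divisor with an isolated log canonical center at a point $x$. The pullback of this divisor to $Y$ may have a much larger non-klt locus. A large Seshadri constant at $x$ would remove the problem. However, the bound of \cite{EKL95} at very general points is only $1/n$, which again leads to a quadratic twist.

We get around this by letting the point move. The divisors then form a single divisor on a product $T\times X$, singular along the graph of a map $T\to X$. Its singularities are transversal to everything pulled back from $X$, on a set that does not depend on $f$. Vanishing on $T\times X$ then gives generation at the sharp threshold. A variant with a varying boundary does the same along any prime divisor. Reducing the family modulo $p$ also gives a count of sections.

\begin{mainthm}
Let $X$ be a smooth projective variety of dimension $n$, and let $A$ be an ample $\Q$-divisor on $X$. Suppose that for some $\sigma>n$, every subvariety $Z$ of dimension $d\geq 1$ satisfies $A^d\cdot Z\ge\sigma^d$. Then there is a closed subset $\Sigma\subset X$ of codimension at least two, depending only on $(X,A)$, such that the following hold.
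\begin{enumerate}
\item Let $f\colon Y\to X$ be any morphism from a smooth projective variety. Let $P$ be a Cartier divisor on $Y$ with
\[
P\sim_\Q K_Y+\Delta+f^*(A+N),
\]
where $\Delta$ is an effective $\Q$-divisor on $Y$ and $N$ is a nef $\Q$-divisor on $X$. Then for every $i\geq0$, the sheaf $R^if_*(\O_Y(P)\otimes\J(\Delta))$ is generated by its global sections at every point of $X\setminus\Sigma$.
\item If $f$ is the identity, this sheaf is also generated at every point where $(X,\Delta)$ is klt.
\item Every Cartier divisor $D$ on $X$ satisfies
\[
\vol(D-K_X-A)\ \le\ n!\,h^0(X,D)\ \le\ \vol(D+A).
\]
\end{enumerate}
\end{mainthm}

Take $f$ to be the identity and $\Delta=N=0$. Then $n=5$, $\sigma=6$ gives the theorem of Ye and Zhu, and $A=mL$ gives the theorem of \cite{OAI26}. The main new points are the independence of $\Sigma$ from $f$ and $\Delta$ in (a), and the inequalities (c). The latter are explicit Riemann--Roch inequalities in the spirit of \cite{KM83}, with no positivity assumption on $D$.

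\begin{cor}\label{cor:main}
Let $L$ be an ample line bundle on a smooth projective variety $X$ of dimension $n$.
\begin{enumerate}
\item Conjecture \ref{conj:PS} holds outside a closed subset of codimension at least two that depends only on $X$, $L$ and $k$.
\item For $m\ge 2n+1$, the system $|K_X+mL|$ defines an injective morphism that is an immersion outside a closed subset of codimension at least two.
\item For $m\ge n$ we have $h^0(X,K_X+mL)\ge (m-n)^nL^n/n!$.
\end{enumerate}
\end{cor}

The threshold $\sigma>n$ is optimal, as $\PP^n$ shows. The factor $n!$ is optimal by asymptotic Riemann--Roch. The codimension of $\Sigma$ cannot be improved, however large $\sigma$ is (Appendix \ref{app:example}). We do not prove Fujita's very ampleness conjecture, which asks for Corollary \ref{cor:main}(b) with $m\geq n+2$ and no exceptional set. Nor do we reach the bound $\binom{m-1}{n}L^n$ that $\PP^n$ suggests in Corollary \ref{cor:main}(c).

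Several ingredients come from earlier work. The deficit is due to Ein \cite{Ein97} and Helmke \cite{Hel97}, and it is a main tool of \cite{YZ20}. Specializing from a smooth point of a center goes back to \cite{AS95}. We apply both to divisors of basis type \cite{FO18}, using bases adapted to two filtrations as in \cite{AZ22}, and the summation formula as in \cite{XZ21}. Bases of sections are also central to \cite{OAI26}, whose flag argument reappears in Lemma \ref{lem:semicont}; no theorem of that preprint is used. Divisors singular along a diagonal appear in \cite{EKL95} and \cite{LPP11}, and Appendix \ref{app:frob} is related to the Frobenius--Seshadri constants of \cite{MS14}.

Section \ref{sec:deficit} defines the deficit of a weighted system. Section \ref{sec:cutting} uses it to cut a log canonical center down to a point. In Section \ref{sec:moving} we let the point move. The main theorem and its corollary are proved in Section \ref{sec:proof}. Appendix \ref{app:frob} contains the input from positive characteristic, and Appendix \ref{app:example} an example.

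\section{The deficit of a weighted system}\label{sec:deficit}

Let $U$ be a smooth affine variety. By a \emph{valuation} we mean $v=b\cdot\ord_E$, where $E$ is a prime divisor over $U$ and $b\in\Q_{\ge0}$. Its log discrepancy $a(v)$ is $b$ times that of $E$. For $b=0$ the center is $U$. We say that $v$ \emph{passes through} a point $z$ if its center contains $z$.

Our reference for multiplier ideals is \cite{Laz04}. We also use the summation formula \cite[Corollary 2]{JM08}: for nonzero ideals on a smooth variety,
\begin{equation}\label{eq:sum}
\J\big((\fa_1+\dots+\fa_s)^t\,\fb^u\big)=\sum_{t_1+\dots+t_s=t}\J(\fa_1^{t_1}\cdots\fa_s^{t_s}\,\fb^u).
\end{equation}

\begin{rmk}\label{rmk:families}
Consider an algebraic family of tuples of divisors and ideals on a smooth variety, with a marked point. By generic smoothness, a log resolution of the total space restricts to log resolutions of the fibers over a dense open subset of the base. By Noetherian induction, the base has a finite partition into locally closed subsets on which the numerical data of these resolutions over the marked point are constant. Moreover, the locus where the log canonical threshold of a family of ideals at the marked point is at most a given number is closed \cite[\S9.5.D]{Laz04}.
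\end{rmk}

\begin{Def}
A \emph{weighted system} is a finite formal sum $\W=\sum c_iV_i$, where $c_i\in\mathbb R_{\ge0}$ and the $V_i\subset\O(U)$ are nonzero finite-dimensional subspaces. Its \emph{members} are the divisors $\sum_ic_i\sum_j\dv(g_{ij})$, where $(g_{ij})_j$ is a basis of $V_i$. We say that $\W$ is \emph{lc at} $z$ if all its members are.

Let $v(\W)$ be the largest value of $v$ on a member. The \emph{deficit} of $\W$ at $z$ is
\[
\df_z(\W)=\inf\{a(w)-w(\W)\mid w(\m_z)\ge1\}\in[-\infty,\infty).
\]
\end{Def}

Thus $\W$ is lc at $z$ if and only if $v(\W)\le a(v)$ for all $v$ through $z$. In that case $\df_z(\W)\ge0$.

A basis is \emph{adapted} to a filtration if each step of the filtration is spanned by part of the basis. The value $v(\W)$ is attained on any choice of bases adapted to the filtrations defined by $v$. Any two filtrations of a finite-dimensional vector space have a common adapted basis \cite[Lemma 3.1]{AZ22}.

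\begin{lemma}\label{lem:add}
Let $v$ and $w$ pass through $z$. Let $\W$ be a weighted system and let $F\subset\O(U)\setminus\{0\}$ be finite. Then there is a valuation $u$ through $z$ with
\[
a(u)\le a(v)+a(w),\qquad u(\W)\ge v(\W)+w(\W),
\]
and $u(g)\ge v(g)+w(g)$ for all $g\in F$.
\end{lemma}

\begin{proof}
Enlarge $F$ by bases of the $V_i$ adapted to both $v$ and $w$. The inequality for $\W$ then follows from those for $F$.

Put $\lambda_g=v(g)+w(g)$ and discard the $g$ with $\lambda_g=0$. If none remain, take $u=0$. Otherwise choose $M>0$ such that all $M/\lambda_g$ are integers, and let $\fa\subset\m_z$ be generated by the $g^{M/\lambda_g}$.

Suppose $0<t<\lct_z(\fa)$. By \eqref{eq:sum} there are $t_g\ge0$ with sum $t$ such that $\sum t_g(M/\lambda_g)\dv(g)$ is klt at $z$. Evaluating $v$ and $w$ on this divisor and adding gives $tM\le a(v)+a(w)$. Hence $M\cdot\lct_z(\fa)\le a(v)+a(w)$. Take a valuation $u$ computing $\lct_z(\fa)$, scaled so that $u(\fa)=M$.
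\end{proof}

\begin{lemma}\label{lem:threshold}
Let $\W$ be lc at $x$, and let $V\subset\O(U)$ be a subspace with $2\le\dim V<\infty$. Then there are $c\ge0$ and a valuation $v'$ through $x$ such that $\W+cV$ is lc at $x$, $v'(\W+cV)=a(v')$, and $v'(V)>0$.
\end{lemma}

\begin{proof}
Let $D$ and $D'$ range over the members of $\W$ and $V$. By Remark \ref{rmk:families}, the threshold $\lct_x(U,D;D')$ takes finitely many values. Let $c$ be the least of them. It is finite because some $D'$ passes through $x$. Take a valuation $v'$ computing it.
\end{proof}

\begin{lemma}\label{lem:semicont}
Let $Z\subset U$ be a subvariety. If $\df_z(\W)\le\delta$ at all smooth points $z$ of $Z$, then the same holds at all points of $Z$.
\end{lemma}

\begin{proof}
Since $\mathbb C$ is uncountable, it suffices to show that $\{z\mid\df_z(\W)<\delta'\}$ is a countable union of closed sets for each $\delta'$.

Fix rational numbers $\alpha>0$ and $\lambda_{i1}\ge\lambda_{i2}\ge\dots\ge0$ with $\alpha-\sum_{i,j} c_i\lambda_{ij}<\delta'$. Given complete flags in the $V_i$, let $\fb_{ij}$ be the ideal generated by the $j$-dimensional step in $V_i$. For sufficiently divisible $M$, there is a valuation $w$ with $a(w)\le\alpha$, $w(\m_z)\ge1$ and $w(\fb_{ij})\ge\lambda_{ij}$ if and only if
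\[
\lct_z\Big(\m_z^M+\sum_{\lambda_{ij}>0}\fb_{ij}^{M/\lambda_{ij}}\Big)\le\frac{\alpha}{M}.
\]
This condition is closed on the product of $U$ with the flag varieties, so its projection to $U$ is closed. The set in question is the union of these projections over all $(\alpha,\lambda_{ij})$.
\end{proof}

\section{Cutting centers down to a point}\label{sec:cutting}

Let $A$ and $\sigma>n$ be as in the main theorem. Fix a positive integer $r$ and a very ample divisor $H\sim_\Q rA$. Fix also $\rho$ and a rational $\varepsilon>0$ with
\begin{equation}\label{eq:constants}
rn<\rho<r\sigma,\qquad \frac n\rho+\varepsilon<\frac1r.
\end{equation}
Every subvariety of dimension $d\ge1$ has $H$-degree greater than $\rho^d$. We call a $\Q$-divisor \emph{small} if it has the form $G=\frac1k\dv(g)$, with $0\neq g\in H^0(X,jH)$ and $j/k\le n/\rho$. For such $G$, the class $A-G-\varepsilon H$ is ample.

In this section and the next, $X$ may be singular and may have any dimension from $1$ to $n$. This allows us to apply the results to prime divisors of the original variety.

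Let $x$ be a smooth point of $X$. Embed $X$ by $|H|$, and let $U$ be a smooth affine neighborhood of $x$ contained in the complement of a hyperplane. Let $R_k\subset\O(U)$ consist of the restrictions of polynomials of degree at most $k$. For a subspace $V\subset R_k$, let $\deg V$ be the sum of the degrees of the elements of a basis adapted to the filtration $(V\cap R_t)_t$.

\begin{lemma}\label{lem:V}
Let $Z\subset U$ be a subvariety of dimension $d\ge1$. There are $k$ and a subspace $V\subset R_k$, with $\dim V\ge2$, that injects into $\O(Z)$ and has the following property. For every smooth point $z$ of $Z$, some basis $(g_j)$ of $V$ satisfies
\[
\sum_j\ord_z(g_j|_Z)\ge\rho\deg V.
\]
\end{lemma}

\begin{proof}
Let $e>\rho^d$ be the degree of the closure of $Z$, and put
\[
h(t)=\dim R_t|_Z=et^d/d!+O(t^{d-1}).
\]
Choose $V\subset R_k$ such that $V\cap R_t$ maps isomorphically onto $R_t|_Z$ for each $t\le k$. Then
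\[
\deg V=\sum_{t=0}^{k-1}\big(h(k)-h(t)\big)=\Big(\frac d{d+1}+o(1)\Big)k\,h(k).
\]
Take a basis adapted to the order of vanishing at $z$ on $Z$, with orders $o_1\le o_2\le\cdots$. Its first $j$ elements are independent modulo $\m_{Z,z}^{o_j+1}$, so $j\le\binom{o_j+d}d\le(o_j+d)^d/d!$. Therefore
\[
\sum_jo_j\ge\frac d{d+1}h(k)\big(d!\,h(k)\big)^{1/d}-d\,h(k)
=\Big(\frac d{d+1}e^{1/d}+o(1)\Big)k\,h(k).
\]
The estimate does not depend on $z$, and any large $k$ will do.
\end{proof}

\begin{prop}\label{prop:cut}
Let $x$ be a smooth point of $X$. Let $\Delta$ be an effective $\mathbb R$-divisor near $x$ such that $(X,\Delta)$ is lc at $x$. Then there are a small divisor $G$ and $\delta>0$ such that $(X,\Delta+(1+\delta)G)$ is lc at $x$, while $(X,(\Delta+G)\cdot\m_x^\varepsilon)$ is not lc at $x$.
\end{prop}

\begin{proof}
After shrinking $U$, we may regard $\Delta$ as a weighted system made of one-dimensional spaces. For a system $\W=\Delta+\sum c_iV_i$ with $V_i\subset R_{k_i}$, put $\deg\W=\sum c_i\deg V_i$. We consider such systems together with a valuation $v$ through $x$, with center $Z$, subject to the conditions
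\begin{equation}\label{eq:state}
\begin{gathered}
\W\text{ is lc at }x,\qquad v(\W)=a(v),\\
\df_z(\W)\le n-\rho\deg\W\quad\text{for all }z\in Z.
\end{gathered}
\end{equation}
They hold for $\W=\Delta$ and $v=0$, since $a(\ord_z)\le n$.

Suppose that they hold and that $\dim Z\ge1$. Choose $V$ by Lemma \ref{lem:V}, then $c$ and $v'$ by Lemma \ref{lem:threshold}. Put $\W'=\W+cV$.

We first bound the deficit of $\W'$. Let $z$ be a smooth point of $Z$. Let $(g_j)$ be the basis from Lemma \ref{lem:V}, with orders $o_j$, so that $g_j\in\m_z^{o_j}+I_Z$. Given $w$ with $w(\m_z)\ge1$, apply Lemma \ref{lem:add} to $lv$, $w$ and $\W$. Here $l$ is a large integer and $F$ consists of generators of $\m_z$ and $I_Z$. The resulting $u$ satisfies $u(\m_z)\ge1$ and $u(I_Z)\ge\max_jo_j$. Hence $u(V)\ge\sum o_j\ge\rho\deg V$. Since $v(\W)=a(v)$, we get
\[
a(u)-u(\W')\le a(w)-w(\W)-c\rho\deg V.
\]
Thus $\df_z(\W')\le n-\rho\deg\W'$. By Lemma \ref{lem:semicont}, this holds at every point of $Z$.

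Next we shrink the center. Choose $0\ne g\in V$ with $v'(g)>0$. Apply Lemma \ref{lem:add} at $x$ to $v$, $v'$ and $\W'$, with $F$ consisting of $g$ and generators of $I_Z$. The resulting valuation $v''$ has $v''(\W')\ge a(v'')$, and equality holds because $\W'$ is lc at $x$. Its center lies in $Z\cap\{g=0\}\subsetneq Z$. So $(\W',v'')$ satisfies \eqref{eq:state} with a smaller center.

After at most $n$ steps we have $Z=\{x\}$. Then $\df_x(\W)\ge0$ gives $\deg\W\le n/\rho$. Choose bases of the $V_i$ adapted both to $v$ and to the degree. They give a member $\Delta+\sum a_j\dv(g_j)$ of $\W$ with $\sum a_j\deg g_j\le n/\rho$. This member is lc at $x$, and $v$ takes the value $a(v)$ on it.

Finally, decrease each nonzero $a_j$ slightly to a rational number, and view $g_j$ as a section of $(\deg g_j)H$. This defines a small divisor $G$. Since $v(\m_x)>0$, we still have $v(\Delta+G)+\varepsilon v(\m_x)>a(v)$.
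\end{proof}

\section{Moving the point}\label{sec:moving}

We treat two situations together:
\begin{enumerate}[label=(\Roman*)]
\item $S=X$ and $B=0$;
\item $X$ is smooth, $S$ is a prime divisor, and $B=S$.
\end{enumerate}
Pullbacks to products are denoted by the same letters as the original objects.

\begin{Def}
A \emph{family along $S$} consists of a smooth affine variety $T$, a smooth morphism $\pi\colon T\to S_{\rm reg}$, and a divisor $G=\frac1k\dv(g)$ on $T\times X$, where $0\ne g\in\O(T)\otimes H^0(X,jH)$ and $j/k\le n/\rho$. We write $\Lambda\subset T\times X$ for the graph of $\pi$, and $I$ for its ideal.

The family is \emph{good for} $c\in[0,1)$ if, at every point of $\Lambda$, the pair $(T\times X,G+cB)$ is klt and $(T\times X,(G+cB)\cdot I^\varepsilon)$ is not lc.
\end{Def}

\begin{lemma}\label{lem:exist}
There are finitely many families along $S$ such that, for every $c\in[0,1)$, one of them is good for $c$.
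\end{lemma}

\begin{proof}
Fix $c_0\in[0,1]$. For $x\in S_{\rm reg}$, apply Proposition \ref{prop:cut} with $\Delta=c_0B$ to get $G_x=\frac1k\dv(g_x)$, where $g_x\in H^0(X,jH)$. We claim that for some integer $l>0$, and all $c\in[0,1)$ with $|c-c_0|<1/l$,
\begin{equation}\label{eq:good}
G_x+cB\text{ is klt at }x,\qquad (G_x+cB)\cdot\m_x^\varepsilon\text{ is not lc at }x.
\end{equation}
The second condition is open in $c$. If $c_0<1$, then $G_x+c_0B$ is a proper convex combination of a klt divisor and an lc divisor. It is therefore klt, which is also an open condition. If $c_0=1$ and $c<1$, then $G_x+cB\le\theta\,(B+(1+\delta)G_x)$ for some $\theta<1$, so $G_x+cB$ is klt. This proves the claim.

For fixed $(j,k,l)$, the pairs $(x,g_x)$ satisfying \eqref{eq:good} form a constructible set, by Remark \ref{rmk:families}. There are countably many triples, so one of these sets dominates $S$. Choose in it a smooth affine variety $T$ that is smooth over $S$, and let $g$ be the tautological section. Shrink $T$ so that a log resolution of $G+B$ and $I$ on $T\times X_{\rm reg}$ restricts to a log resolution of each fiber over $T$. The family is then good for all $c\in[0,1)$ with $|c-c_0|<1/l$. We conclude by the compactness of $[0,1]$.
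\end{proof}

The next lemma is the source of the uniformity: the set $S^\circ$ is chosen before the morphism $f$.

\begin{lemma}\label{lem:compare}
For each family along $S$ there is a dense open subset $S^\circ\subset\pi(T)$ with the following property. Suppose that the family is good for $c$, and let $t\in T$ with $x=\pi(t)\in S^\circ$. Let $f\colon Y\to X$ be a morphism from a smooth projective variety with $x\in f(Y)\not\subset\supp B$. Let $\Delta$ be an effective $\Q$-divisor on $Y$.

Then $T\times f(Y)$ lies neither in $\supp G$ nor in $\Lambda$, so that the ideals
\[
\J^-=\J(\Delta+G),\qquad \J^+=\J\big((\Delta+G)\cdot I^\varepsilon\big)
\]
are defined on $T\times Y$. For $0<\eta\ll1$ put
\[
\fa=\J\big(\Delta+(1-c-\eta)f^*B\big),\qquad
\fa'=\begin{cases}0&\text{in case \textup{(I)}},\\ \J\big(\Delta+(1-c)f^*B\big)&\text{in case \textup{(II)}}.\end{cases}
\]
Then in a neighborhood of $\{t\}\times f^{-1}(x)$ we have
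\begin{align}
\fa\cdot\O_{T\times Y}&\subset\J^-,\label{eq:lower}\\
\J^+&\subset\big(I\cdot\J(\Delta)+\fa'\big)\cdot\O_{T\times Y}.\label{eq:upper}
\end{align}
\end{lemma}

\begin{proof}
Let $\mu\colon W\to T\times X_{\rm reg}$ be a log resolution of $G+B$. Let $E$ be the simple normal crossing divisor formed by the exceptional locus and the preimage of $\supp(G+B)$. Count $W$ itself among the strata of $E$. By generic smoothness we may choose $S^\circ$ so that every stratum mapping into $S$ is empty or smooth over $S^\circ$.

Let $\beta$ be a local equation of $B$ at $x$, with $\beta=1$ in case (I). Take $\eta$ so small that $c_1=c+\eta<1$ and $G+c_1B$ is klt at $(t,x)$. We claim that there are an analytic neighborhood $\Omega$ of $t$ and a constant $C$ such that
\begin{equation}\label{eq:fubini}
\int_\Omega|g(t',y)|^{-2/k}\,dt'\le C\,|\beta(y)|^{-2(1-c_1)}
\end{equation}
for all $y$ near $x$ with $\beta(y)\ne0$.

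Let $y'$ be a tuple of local functions on $X$ that restrict to coordinates on $S$ at $x$. By the choice of $S^\circ$, each point of $\mu^{-1}(t,x)$ has local coordinates $(z_1,\dots,z_s,y')$ with $E\subset\{z_1\cdots z_s=0\}$. The klt condition bounds the pullback of the measure $|g|^{-2/k}|\beta|^{-2c_1}dt'\,dy$ by a constant times
\[
\prod_i|z_i|^{2a_i-2}\,dz\,dy',\qquad a_i>0,
\]
on a small polydisc.

In case (I), the pushforward of this measure to $X$ has bounded density. In case (II), we can arrange that $\beta=\prod z_i^{m_i}$ with $m_1>0$. Bound $|z_1|^{2a_1}$ by $1$, replace the variable $\log z_1$ by $\log\beta$, and integrate out $z_2,\dots,z_s$. The pushforward then has density at most a constant times $|\beta|^{-2}$.

Finitely many polydiscs cover $\mu^{-1}(t,x)$. So in both cases \eqref{eq:fubini} holds for almost all $y$, and by Fatou's lemma for all $y$ with $\beta(y)\ne0$.

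It follows that $T\times f(Y)\not\subset\supp G$. If $T\times f(Y)\subset\Lambda$, then $f(Y)=S$ is a point, which is excluded. The inclusion \eqref{eq:lower} follows from \eqref{eq:fubini} by Fubini's theorem and the analytic description of multiplier ideals \cite[\S9.3.D]{Laz04}.

For \eqref{eq:upper}, shrink $X$ around $x$ and embed $T\times Y$ in $(T\times X)\times Y$ by the graph of $f$. We use two facts from \cite[\S\S9.5.A--B]{Laz04}. The multiplier ideal of an external sum is the product of the multiplier ideals. Also, for a smooth subvariety $M$ not contained in the support of $D$, one has $\J(M,D|_M)\subset\J(D)\cdot\O_M$. If $M$ is a hypersurface, one even has $\J(M,D|_M)\subset\J(D+(1-\eta)M)\cdot\O_M$. The same statements hold with ideals.

In case (I) they give
\[
\J^+\subset\J(G\cdot I^\varepsilon)\cdot\J(\Delta)\cdot\O_{T\times Y},
\]
and $\J(G\cdot I^\varepsilon)\subset I$ because the family is good.

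In case (II), $T\times Y$ lies in the smooth hypersurface $M=\{\beta=\beta\circ f\}$ of $(T\times X)\times Y$. The equation of $M$ belongs to the ideal $(\beta,\beta\circ f)$. Restricting first to $M$ and using \eqref{eq:sum}, we obtain
\[
\J^+\subset\sum_{c'+b'=1-\eta}\J\big((G+c'B)\cdot I^\varepsilon\big)\cdot\J(\Delta+b'f^*B)\cdot\O_{T\times Y}.
\]
If $c'\ge c-\eta$, the first factor lies in $I$, since the family is good and $\eta$ is small. Otherwise $b'>1-c$, and the second factor lies in $\fa'$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $f$, $\Delta$, $P$ and $N$ be as in part (a). For a variety $T$, write $f_T$ for the induced map $T\times Y\to T\times X$.

\begin{lemma}\label{lem:vanishing}
Let $T$ be smooth and affine. On $T\times X$, let $G\sim_\Q\lambda H$ be effective with $\lambda\le n/\rho$, and let $I$ be the ideal of the graph of a morphism $T\to X$. Suppose that $T\times f(Y)$ lies neither in $\supp G$ nor in the graph. Then
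\[
H^1\Big(T\times X,\ R^if_{T*}\big(\O(P)\otimes\J((\Delta+G)\cdot I^\varepsilon)\big)\Big)=0.
\]
\end{lemma}

\begin{proof}
We use Koll\'ar's vanishing theorem in the following form \cite[Theorem 6.3(ii)]{Fuj11}. Let $\phi\colon W\to X'$ and $X'\to T$ be projective, with $W$ smooth and $T$ affine. Let $P_W\sim_\Q K_W+\Delta_W+\phi^*A'$ be Cartier, where $\Delta_W$ is a simple normal crossing boundary and $A'$ is ample over $T$. Then the sheaves $R^i\phi_*\O(P_W)$ have no higher cohomology.

Let $\nu\colon W\to T\times Y$ be a log resolution of $\Delta+G$ and $I$, with $I\cdot\O_W=\O(-F)$. Put $\phi=f_T\circ\nu$ and
\[
\Theta=\nu^*(\Delta+G)+\varepsilon F,\qquad P_W=\nu^*P+K_{W/T\times Y}-\lfloor\Theta\rfloor.
\]
By local vanishing, the sheaf in the lemma is $R^i\phi_*\O(P_W)$. We have
\[
P_W\sim_\Q K_W+\{\Theta\}+\varepsilon(\phi^*H-F)+\phi^*\big(A+N-(\lambda+\varepsilon)H-K_T\big).
\]
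The divisor in the last bracket is ample over $T$, by \eqref{eq:constants}. The system $|\phi^*H-F|$ is free, because $H$ is very ample and $T$ is affine. Take $\Delta_W=\{\Theta\}+\varepsilon Q$ for a general member $Q$ of it.
\end{proof}

\subsection{Klt points}
Let $f$ be the identity and let $(X,\Delta)$ be klt at $x$. Take $G$ from Proposition \ref{prop:cut}. The ideal $\J^-=\J(\Delta+G)\subset\J(\Delta)$ is trivial at $x$, while $\J^+=\J((\Delta+G)\cdot\m_x^\varepsilon)$ lies in $\m_x$. The two ideals agree away from $x$.

Lemma \ref{lem:vanishing}, with $T$ a point, gives $H^1(X,\O(P)\otimes\J^+)=0$. So some section of $\O(P)\otimes\J^-$ does not vanish at $x$. This proves (b).

\subsection{Lifting along a family}
Put $\F=R^if_*(\O(P)\otimes\J(\Delta))$, and let $\mathcal E\subset\F$ be the subsheaf generated by the global sections. For an ideal $\fb\subset\J(\Delta)$, let $\F(\fb)$ be the image of $R^if_*(\O(P)\otimes\fb)$ in $\F$.

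\begin{lemma}\label{lem:lift}
In the situation of Lemma \ref{lem:compare}, we have $\F(\fa)_x\subset\F(\fa')_x+\mathcal E_x$.
\end{lemma}

\begin{proof}
Put $\mathcal R^\pm=R^if_{T*}(\O(P)\otimes\J^\pm)$. The kernel and cokernel of $\mathcal R^+\to\mathcal R^-$ are supported on the affine variety $\Lambda$. They are therefore globally generated and have no higher cohomology. By Lemma \ref{lem:vanishing}, the image of this map has $H^1=0$. Hence $\mathcal R^-$ is generated by its global sections together with the image of $\mathcal R^+$.

Let $\mathrm{pr}\colon T\times X\to X$ be the projection, and put $\overline\F=\F/\F(\fa')$. The inclusion $\J^-\subset\J(\Delta)\cdot\O_{T\times Y}$, flat base change, and restriction to $\Lambda\cong T$ give a map
\[
\theta\colon\mathcal R^-\longrightarrow\mathrm{pr}^*\F\longrightarrow\pi^*\overline\F.
\]

We claim that $\theta$ kills the image of $\mathcal R^+$ near $(t,x)$. The sheaf $\mathcal Q=\O(P)\otimes(\J(\Delta)/\fa')$ is annihilated by the ideal of $S$. By the long exact sequence, $\overline\F$ is a subsheaf of the $\O_S$-module $R^if_*\mathcal Q$. Since $\pi\colon T\to S$ is flat,
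\[
\pi^*\overline\F\hookrightarrow\pi^*R^if_*\mathcal Q
=R^if_{T*}\Big(\O(P)\otimes\frac{\J(\Delta)\cdot\O_{T\times Y}}{(I\cdot\J(\Delta)+\fa')\cdot\O_{T\times Y}}\Big).
\]
By \eqref{eq:upper}, the map from $\mathcal R^+$ to the last sheaf is induced by the zero map. This proves the claim.

So the image of $\theta$ at $t$ is generated by the images of global sections of $\mathcal R^-$. These come from $H^0(\mathrm{pr}^*\F)=\O(T)\otimes H^0(\F)$. Thus the image of $\theta$ lies in that of $\pi^*\mathcal E$. By \eqref{eq:lower}, it contains the image of $\pi^*\F(\fa)$. The lemma follows because $\O_{S,x}\to\O_{T,t}$ is faithfully flat.
\end{proof}

\subsection{The exceptional set}

\subsubsection*{General points of $X$}
In case (I) we have $\fa=\J(\Delta)$ and $\fa'=0$. So Lemma \ref{lem:lift} gives $\F_x=\mathcal E_x$ for all $x$ in a dense open set $X^\circ$ that is independent of $f$, $\Delta$, $P$ and $i$. (If $x\notin f(Y)$, there is nothing to prove.)

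Now let $S$ be one of the finitely many prime divisors in $X\setminus X^\circ$.

\subsubsection*{Assume that $f(Y)\subset S$}
If $S$ is a point, then $\F$ is globally generated. Otherwise apply the previous paragraph to $f\colon Y\to S$ and $A|_S$. This is allowed, since the lemmas used in case (I) do not require the target to be smooth. We get generation on a dense open subset of $S$ that is independent of $f$, $\Delta$, $P$ and $i$.

\subsubsection*{Assume that $f(Y)\not\subset S$}
Let $x$ lie in the intersection of the sets $S^\circ$ of the finitely many families from Lemma \ref{lem:exist}. Choose $0=b_0<b_1<\dots<b_l=1$ such that $\J_b=\J(\Delta+bf^*S)$ is constant on each interval $[b_{s-1},b_s)$. Lemma \ref{lem:lift}, applied to a family that is good for $c=1-b_s$, gives
\[
\F(\J_{b_{s-1}})_x\subset\F(\J_{b_s})_x+\mathcal E_x.
\]
Hence $\F_x\subset\F(\J_1)_x+\mathcal E_x$. Since $\J_1=\J(\Delta)\otimes\O(-f^*S)$, we have $\F(\J_1)_x\subset\m_x\F_x$. Nakayama's lemma gives $\F_x=\mathcal E_x$.

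We have obtained generation on $X^\circ$ and on a fixed dense open subset of each prime divisor in its complement. Let $\Sigma$ be the closure of the set of remaining points. This proves (a).

\subsection{The volume inequalities}
We may assume that $A=H/r$. Let $X_p$ be a reduction as in Proposition \ref{prop:frob}, with function field $K$. Let $q=p^e$ be large and put $j=\lfloor q/r\rfloor$. Choose a basis $\varphi_1,\dots,\varphi_{q^n}$ of $K$ over $K^q$ inside $H^0(X_p,jH)$.

Let $D$ be a Cartier divisor on $X_p$. The map $(s_i)\mapsto\sum s_i^q\varphi_i$ is injective and semilinear over the perfect ground field, so
\[
q^nh^0(X_p,D)\le h^0(X_p,qD+jH).
\]
For the other direction, consider the trace of Frobenius
\[
\mathrm{Tr}\colon F^e_*\O\big(K_{X_p}+q(D-K_{X_p})\big)\to\O(D).
\]
It is nonzero at the generic point, and the $\varphi_i$ span $K$ over $K^q$. Therefore $s\mapsto(\mathrm{Tr}(s\varphi_i))_i$ is injective, and
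\[
h^0\big(X_p,K_{X_p}+q(D-K_{X_p})-jH\big)\le q^nh^0(X_p,D).
\]

In any characteristic, $h^0(lD_1+D_2)=\vol(D_1)l^n/n!+o(l^n)$ for Cartier divisors $D_1$ and $D_2$; see \cite[\S2.2.C]{Laz04} and \cite{LM09}. Write $\vol_p$ for the volume on $X_p$. Letting $e\to\infty$ gives
\begin{equation}\label{eq:RRp}
\vol_p(D-K_{X_p}-A)\le n!\,h^0(X_p,D)\le\vol_p(D+A).
\end{equation}

Now let $D$ be a divisor on $X$. Choose the reduction so that $h^0(X_p,D)=h^0(X,D)$. Since $\vol\le\vol_p$ by semicontinuity, the lower bound in (c) follows.

For the upper bound, fix $l\geq1$ and put $D_l=K_X+H+l(rD+H)$. Choose the reduction so that also $h^0(X_p,D_l)=h^0(X,D_l)$. Since $D_l-K_X-A=lr(D+A)+(r-1)A$, both halves of \eqref{eq:RRp} give
\[
n!\,h^0(X,D)\le\vol_p(D+A)\le\frac{\vol_p(D_l-K_{X_p}-A)}{(lr)^n}\le\frac{n!\,h^0(X,D_l)}{(lr)^n}.
\]
The right side tends to $\vol(D+A)$ as $l\to\infty$. This proves (c), and with it the main theorem.\qed

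\subsection{Proof of Corollary \ref{cor:main}}
(a) We follow the descent argument of \cite{PS14}. Take $\Sigma$ for $A=(n+\frac1k)L$, and put $U=X\setminus\Sigma$ and $\F_l=f_*\omega_Y^k\otimes L^l$. We may assume that $\F_l|_U\ne0$. The sheaf $\F_l$ is globally generated for all large $l$. So it suffices to show that generation of $\F_l$ on $U$ implies that of $\F_{l-1}$ whenever $l>k(n+1)$.

After blowing up $Y$, the image of $f^*f_*\omega_Y^k\to\omega_Y^k$ is $\omega_Y^k(-E)$, where $E$ has simple normal crossing support. The system $|kK_Y-E+lf^*L|$ is free over $U$. Let $D$ be a general member, and put
\[
\Delta=\tfrac{k-1}kD+\big\{\tfrac{k-1}kE\big\},\qquad
P=kK_Y-\big\lfloor\tfrac{k-1}kE\big\rfloor+(l-1)f^*L.
\]
Then $\Delta$ is klt over $U$, and $P\sim_\Q K_Y+\Delta+(\frac lk-1)f^*L$ with $\frac lk-1\ge n+\frac1k$. The sheaf $f_*(\O(P)\otimes\J(\Delta))$ is a subsheaf of $\F_{l-1}$ and equals it on $U$. The main theorem shows that it is generated on $U$.

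(b) Take $\Sigma$ for $A=(n+\frac12)L$. The divisor $P=K_X+mL$ is free by the main theorem. Given $x\in X$, take $G$ from Proposition \ref{prop:cut} with zero boundary, and let $\gamma<\varepsilon$ be the log canonical threshold of $\m_x$ with respect to $(X,G)$ at $x$. Then $\J(G\cdot\m_x^\gamma)$ equals $\m_x$ near $x$. Using general hyperplane sections through $x$, we get an effective $\Delta\sim_\Q G+\gamma H$ with the same multiplier ideal \cite[Proposition 9.2.26]{Laz04}.

The class $mL-A-\Delta$ is ample, so the main theorem applies to $\O(P)\otimes\J(\Delta)$. If $x\notin\Sigma$, part (a) of the theorem shows that $|P|$ separates tangent vectors at $x$. Now let $x$ be arbitrary and let $y\ne x$. If $\Delta$ is klt at $y$, part (b) gives a section vanishing at $x$ but not at $y$. Otherwise Nadel vanishing gives a section vanishing at $y$ but not at $x$.

(c) Apply part (c) of the main theorem with $D=K_X+mL$ and $A=tL$, and let the rational number $t$ decrease to $n$.\qed

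\appendix

\section{Families in positive characteristic}\label{app:frob}

Take $H$ effective, so that the spaces $H^0(jH)$ form an increasing chain of spaces of rational functions. Spread the data out over a finitely generated subring of $\mathbb C$. By a \emph{reduction} $X_p$ we mean a geometric closed fiber, of characteristic $p$.

\begin{prop}\label{prop:frob}
Let $X$ and $A$ be as in the main theorem. The following holds for all reductions $X_p$ over a dense open subset of a suitable base. For all large powers $q$ of $p$, the space $H^0(X_p,\lfloor q/r\rfloor H)$ spans the function field $K$ of $X_p$ over $K^q$.
\end{prop}

\begin{proof}
Take a good family $G=\frac1k\dv(g)$ along $S=X$. Replacing $g$ by a power, we may assume that $k\varepsilon$ is an integer. At the generic point of $\Lambda$, the ideal $\J(g^{1/k})$ is trivial and $\J((gI^{k\varepsilon})^{1/k})\subset I$.

Over a dense open subset of the base, these multiplier ideals reduce to the corresponding test ideals \cite[Theorem 6.8]{HY03}. In a regular $F$-finite ring and for $q$ large, the test ideal $\tau(\fb^t)$ is the smallest ideal $J$ with $\fb^{\lceil tq\rceil}\subset J^{[q]}$ \cite[\S2]{BMS08}. Put $a=\lceil q/k\rceil$. In the local ring $R$ of $T_p\times X_p$ at the generic point of $\Lambda$, we therefore have
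\begin{equation}\label{eq:test}
g^a\notin I^{[q]},\qquad g^aI^{k\varepsilon a}\subset I^{[q]}.
\end{equation}

Let $K_T$ be the function field of $T_p$. It contains $K$ through $\pi^*$. Choose a separating transcendence basis $y_1,\dots,y_n\in H^0(X_p,H)$ of $K$, and put $t_i=\pi^*y_i$ and $z_i=y_i-t_i$. The monomials $y^\alpha$ with $0\le\alpha_i<q$ form a basis of $K$ over $K^q$, and
\[
R/I^{[q]}=K_T\otimes_{K^q}K=K_T[z_1,\dots,z_n]/(z_1^q,\dots,z_n^q).
\]

Let $z^\gamma$ be a monomial of maximal degree such that $s=g^az^\gamma$ is nonzero in this ring. By \eqref{eq:test} it exists, and $|\gamma|<k\varepsilon a$. The element $s$ lies in the socle, so up to a factor in $K_T^*$ it equals
\[
\prod_i(y_i-t_i)^{q-1}=\sum_\alpha t^{(q-1,\dots,q-1)-\alpha}\otimes y^\alpha.
\]
On the other hand, $s$ comes from $K_T\otimes H^0(X_p,(ja+|\gamma|)H)$. By \eqref{eq:constants}, we have $ja+|\gamma|\le\lfloor q/r\rfloor$ for large $q$.

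Let $\ell\colon K\to K^q$ be a $K^q$-linear form that kills $H^0(X_p,\lfloor q/r\rfloor H)$. Applying $1\otimes\ell$ to $s$ gives
\[
\sum_\alpha t^{(q-1,\dots,q-1)-\alpha}\,\ell(y^\alpha)=0.
\]
These monomials in $t$ are linearly independent over $K^q$, so $\ell=0$.
\end{proof}

\section{The exceptional set is necessary}\label{app:example}

We use Miranda's surfaces \cite[Example 5.2.1]{Laz04}. Fix integers $\nu>m>n\geq2$. Take an integral plane curve $C$ of degree $\nu+1$ with an ordinary point $x$ of multiplicity $\nu$. All members of a general pencil containing $C$ are integral. Let $X$ be the blow-up of the base points of this pencil, and let $E$ be an exceptional curve. Then $C$ becomes a fiber of $X\to\PP^1$, and $L=2C+E$ is ample with $L\cdot C=1$.

For $a$ large, let $Q\in|aL|$ be a general curve through $x$, and put
\[
\Delta=\Big(1-\frac1{a\nu}\Big)C+\frac1aQ,\qquad P=K_X+C+(m+1)L.
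\]
Then $P\sim_\Q K_X+\Delta+A+N$, with $A=mL$ and $N=\frac1{a\nu}C$ nef. One blow-up shows that $\J(\Delta)=\m_x^{\nu-1}$ near $x$.

The normalization of $C$ is $\PP^1$, and $P\cdot C=\nu(\nu-1)+m-1$. Sections of $\O(P)\otimes\J(\Delta)$ vanish to order at least $\nu-1$ at the $\nu$ points over $x$. Their restrictions to $C$ therefore span a space of dimension at most $m$. A section that vanishes on $C$ lies in $\m_x^\nu$. Since $\dim\m_x^{\nu-1}/\m_x^\nu=\nu>m$, the sheaf $\O(P)\otimes\J(\Delta)$ is not generated at $x$.

On $X\times\PP^{n-2}$, polarized by $m(L\boxtimes\O(1))$, the K\"unneth formula now shows that $\Sigma$ must contain $\{x\}\times\PP^{n-2}$.

\end{document}
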